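\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\r{\mathbb{R}}
\def\c{\mathbb{C}}
\def\z{\mathbb{Z}}
\def\t{\mathsf{t}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}

\title[Uniqueness without symmetry]{Uniqueness of the singly periodic genus-one helicoid without symmetry assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a properly embedded minimal torus with two helicoidal ends and total curvature $-8\pi$, in the quotient of $\r^3$ by a translation, is the singly periodic genus-one helicoid of Hoffman, Karcher and Wei. No symmetry is assumed. This completes the classification of the embedded minimal tori of least total curvature in such quotients: they come from Riemann's examples, Scherk's singly periodic surfaces, or this helicoid.
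\end{abstract}

\maketitle

\section{Introduction}

After W.H. Meeks and H. Rosenberg characterized the helicoid \cite{mr3}, the natural next question was whether a helicoid with a handle is also determined by its topology and its ends. The first surface of this kind known to be embedded was the singly periodic genus-one helicoid $\mathcal H_1$, constructed by D. Hoffman, H. Karcher and F. Wei \cite{hkw}. It is properly embedded and invariant under a vertical translation, and its quotient is a torus with two helicoidal ends and total curvature $-8\pi$. M. Weber, D. Hoffman and M. Wolf later deformed it through screw-motion invariant surfaces to an embedded nonperiodic genus-one helicoid \cite{whw}.

The known characterizations of $\mathcal H_1$ all assume a symmetry. When the surface contains a vertical line and two horizontal lines, the Weierstrass data depend on two real parameters \cite{hkw}, and L. Ferrer and F. Mart\'{\i}n showed that the period problem for these data has a single solution \cite{fm}. A. Alarc\'on, L. Ferrer and F. Mart\'{\i}n then removed the assumption on the horizontal lines.

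\begin{theorem}[\cite{afm}]\label{th:afm}
Let a properly embedded minimal surface be invariant under a vertical translation, with a quotient of genus one, two helicoidal ends and total curvature $-8\pi$. If the surface is symmetric about a vertical line, then it is $\mathcal H_1$.
\end{theorem}

In the other direction, J. Bernstein and C. Breiner proved that every embedded genus-one helicoid is symmetric about a normal line, and they included an argument of Mart\'{\i}n for the periodic case \cite{bb}. That symmetry is holomorphic and puts no restriction on the conformal type. The symmetry in Theorem \ref{th:afm}, which is also assumed in \cite{hw}, is antiholomorphic, and it is what forces the torus to be rhombic. Our main result shows that it need not be assumed.

\begin{theorem}\label{th:main}
Let $\t$ be a translation of $\r^3$, and let $M\subset\r^3/\langle\t\rangle$ be a properly embedded orientable minimal surface with genus one, two helicoidal ends and total curvature $-8\pi$. Then, up to a similarity, $M$ is the quotient of $\mathcal H_1$ by its period.
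\end{theorem}

Similarities are allowed to reverse orientation. The Gauss map of a torus has degree at least two, so $8\pi$ is the least possible absolute total curvature in genus one. Planar ends and Scherk ends were treated in \cite{lrw,mpr,mw}, and we obtain the full list.

\begin{theorem}\label{th:class}
Let $M\subset\r^3/\langle\t\rangle$ be a connected, properly embedded, orientable minimal surface with genus one and total curvature $-8\pi$. Then the lift of $M$ to $\r^3$ is a Riemann example, a singly periodic Scherk surface, or $\mathcal H_1$.
\end{theorem}

We do not prove Theorem \ref{th:main} by producing a symmetry, and we do not use Theorem \ref{th:afm}. We treat the period problem on all tori at once. Its vertical part prescribes the periods only modulo $\t$, so it consists of infinitely many systems of equations. Embeddedness reduces them to one, through the section of the surface by an extremal vertical tangent plane. We then write the remaining system with theta functions and show that it has at most one solution. This last step uses explicit numerical inequalities, all obtained by bounding rapidly convergent series term by term.

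Two ingredients have appeared before. A one-form on a torus with a double pole, a double zero and real periods is the slit model of \cite{whw}. The tori that carry such a form are those on which a half period is a degenerate critical point of the Green function, a condition studied by C.-S. Lin and C.-L. Wang \cite{lw}. Our argument is specific to translations, and it does not settle the uniqueness of the nonperiodic genus-one helicoid.

\section{Preliminaries}

A conformal minimal immersion with Weierstrass data $(g,\Phi_3)$ is given by
$$(x_1,x_2,x_3)=\Re\int(\Phi_1,\Phi_2,\Phi_3),\qquad \Phi_1=\frac12\Big(\frac1g-g\Big)\Phi_3,\quad \Phi_2=\frac i2\Big(\frac1g+g\Big)\Phi_3 .$$
The zeros of $\Phi_3$ are the zeros and poles of $g$, with the same order. If $\t$ is vertical and has length $h$, the immersion is well defined in $\r^3/\langle\t\rangle$ when every closed curve $\gamma$ satisfies
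\begin{equation}\label{periods}
\overline{\int_\gamma g\Phi_3}=\int_\gamma\frac{\Phi_3}{g},\qquad \Re\int_\gamma\Phi_3\in h\z .
\end{equation}

We need two results of Meeks and Rosenberg. The first \cite{mr2} concerns a connected, properly embedded, orientable minimal surface $M\subset\r^3/\langle\t\rangle$ of finite total curvature. It is conformally a punctured compact surface, and its Weierstrass data extend meromorphically. Its ends are all planar, all of Scherk type, or all helicoidal. Its total curvature is $-4\pi\deg g=2\pi(\chi(M)-\mathcal W)$, where a Scherk end contributes $0$ to the winding number $\mathcal W$, a planar end contributes $1$, and a helicoidal end at least $1$. Helicoidal ends have parallel limit normals, which we take to be vertical. At each of them $\Phi_3$ has a simple pole with imaginary residue.

The second result is the maximum principle at infinity \cite{mr1}: two disjoint properly embedded minimal surfaces with compact boundaries in a complete flat three-manifold are at positive distance.

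We also fix some notation for the lattice $\z+\tau\z$ (see \cite{ww}). Put $q=e^{i\pi\tau}$, $\omega_0=(1+\tau)/2$ and $\eta=\zeta(z+1)-\zeta(z)$. Let
$$\theta_1(z)=2\sum_{k\ge0}(-1)^kq^{(k+1/2)^2}\sin(2k+1)\pi z,\qquad \theta_3(z)=\sum_{k\in\z}q^{k^2}e^{2\pi ikz},$$
and let $\theta_2,\theta_4$ be the usual theta constants. Then $\wp+\eta=-(\log\theta_1)''$ and
\begin{equation}\label{classical}
\begin{gathered}
\wp(z)-\wp(\omega_0)=\Big(\frac{\pi\theta_2\theta_4\theta_3(z)}{\theta_1(z)}\Big)^2,\\
\wp(\tfrac12)-\wp(\omega_0)=\pi^2\theta_4^4,\qquad \wp(\omega_0)-\wp(\tfrac\tau2)=\pi^2\theta_2^4 .
\end{gathered}
\end{equation}
For $u\in\c$ define
$$\xi=qe^{-2\pi iu},\qquad W=-\frac{\theta_3'(u)}{2\pi i\,\theta_3(u)},\qquad p=\frac{\wp(u+\omega_0)+\eta}{4\pi^2}.$$
As a function of $(q,\xi)$,
$$\theta_3(u)=\sum_{k\in\z}q^{k^2-k}\xi^k=\prod_{k\ge1}(1-q^{2k})(1+q^{2k-2}\xi)(1+q^{2k}\xi^{-1}).$$
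We have $W=\xi\partial_\xi\log\theta_3$ and $p=\xi\partial_\xi W$. The series shows that $q\partial_q\log\theta_3=p+W^2-W$. Hence the product gives
\begin{equation}\label{Wp}
W=\frac{\xi}{1+\xi}+W_1,\qquad p=W(1-W)+\rho,
\end{equation}
where
\begin{align*}
W_1&=\sum_{k\ge1}\Big(\frac{q^{2k}\xi}{1+q^{2k}\xi}-\frac{q^{2k}\xi^{-1}}{1+q^{2k}\xi^{-1}}\Big),\\
\rho&=\sum_{k\ge1}2k\Big(\frac{q^{2k}\xi}{1+q^{2k}\xi}+\frac{q^{2k}\xi^{-1}}{1+q^{2k}\xi^{-1}}-\frac{q^{2k}}{1-q^{2k}}\Big).
\end{align*}
Finally, let $p_0$ be the value of $p$ at $u=0$, and put
$$p_0(q)=2\sum_{k\ge1}\frac{q^{2k-1}}{(1+q^{2k-1})^2},\qquad D(q)=\frac{4p_0^2}{\theta_2^4\theta_4^4}.$$

\begin{lemma}\label{lem:series}
Write $2/p_0=1/q+2+f_1$ and $1/D=1/q-4+f_2$. If $|q|\le0.1$, then $|f_1|\le6|q|^2$ and $|f_2|\le11|q|^2$. If $|q|\le0.06$, then also $|qf_1'|\le12|q|^2$ and $|qf_2'|\le22|q|^2$.
\end{lemma}

\begin{proof}
The classical expansions are
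\begin{align*}
\frac{p_0}{2q}&=1-2q+4q^2-4q^3+6q^4-8q^5+8q^6-\cdots,\\
\Theta:=\frac{\theta_2^4\theta_4^4}{16q}&=1-8q+28q^2-64q^3+126q^4-224q^5+344q^6-\cdots .
\end{align*}
Up to sign, the coefficient of $q^{k-1}$ is the sum of $d$, respectively $d^3$, over the divisors $d$ of $k$ with $k/d$ odd. Put $\Pi=(1+2q)p_0/(2q)=1+4q^3-2q^4+4q^5-\cdots$. Then
$$f_1=\frac{(1+2q)(1-\Pi)}{q\Pi},\qquad f_2=\frac{(1+2q)^2\Theta-(1-4q)\Pi^2}{q\Pi^2}=\frac{8q^3+18q^4-16q^6-\cdots}{q\Pi^2}.$$
The norm $\|\sum c_kq^k\|=\sum|c_k|10^{-k}$ is submultiplicative. We have $\|(\Pi-1)/q^3\|\le4.3$, and the last numerator divided by $q^3$ has norm at most $10.1$. So $\|f_1/q^2\|\le6$ and $\|f_2/q^2\|\le11$. The bounds for the derivatives follow because $(k+2)(0.6)^k\le2$ for $k\geq 0$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

Let $M$ be as in the theorem. Then $M$ is a torus $T=\c/\Gamma$ with two punctures $E_1,E_2$, and $\deg g=2$. The lift of $M$ to $\r^3$ is connected by the strong half-space theorem \cite{hm}, and it separates $\r^3$. Its normals therefore alternate along a distant line parallel to $\t$, so the two ends have opposite normals. Since $\Phi_3$ has two poles, it has two zeros $V_1,V_2$. After relabeling,
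$$(g)=\frac{E_1V_1}{E_2V_2},\qquad(\Phi_3)=\frac{V_1V_2}{E_1E_2}.$$
Each of the forms $g\Phi_3$ and $\Phi_3/g$ has a single pole, and hence no residue. Thus the period around an end is vertical, and so is $\t$. Let $h$ be its length.

Place $E_2$ at $0$ and $E_1$ at $u$. By Abel's theorem $V_1=\omega$ and $V_2=u+\omega$ for a half period $\omega$. With $e=\wp(\omega)$, we get $g\Phi_3=c_1(\wp(z)-e)\,dz$ and $\Phi_3/g=c_2(\wp(z-u)-e)\,dz$. By Legendre's relation, $(\wp-e)\,dz$ has a nonzero period. So \eqref{periods} gives $|c_1|=|c_2|$, and a rotation about the vertical axis makes $c_1=c_2$. After multiplying $z$ by a constant,
\begin{equation}\label{data}
g\Phi_3=(\wp(z)-e)\,dz,\qquad\frac{\Phi_3}{g}=(\wp(z-u)-e)\,dz,
\end{equation}
and \emph{all the periods of $(\wp-e)\,dz$ are real}. The residues of $\Phi_3$ are $\pm is$ with $s>0$. Therefore
\begin{equation}\label{s}
\wp(u)-e=-s^2,\qquad 2\pi s=Nh\quad\text{for some integer }N\ge1 .
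\end{equation}
The involution $\iota(z)=u-z$ fixes $\Phi_1$ and changes the signs of $\Phi_2$ and $\Phi_3$. This is the normal symmetry of \cite{bb}.

Put $w=\wp-e$ and $y=\wp'/2$. The torus is then $y^2=w(w+\kappa_1)(w+\kappa_2)$, where $\kappa_1+\kappa_2=3e$.

\begin{lemma}\label{lem:kappa}
After relabeling, $\kappa_1$ lies in the open first quadrant and $\kappa_2$ in the open fourth quadrant.
\end{lemma}

\begin{proof}
The integral of $w\,dw/y$ between any two of the points $0,-\kappa_1,-\kappa_2$ is real. If these points were collinear, the integrals over the two segments between consecutive points would be nonzero and perpendicular. So $\kappa_2/\kappa_1\notin\r$.

On the segment $w=-t\kappa_1$, $0<t<1$, the square of the integrand is a positive multiple of $-\kappa_1^2/(\kappa_2-t\kappa_1)$. The integrand must be real for some $t=t_1$. Hence
$$\kappa_2/\kappa_1=t_1-\lambda_1\kappa_1\quad\text{and likewise}\quad\kappa_1/\kappa_2=t_2-\lambda_2\kappa_2,$$
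with $t_j,\lambda_j>0$. It follows that $\Im\kappa_1\Im\kappa_2<0$, say $\arg\kappa_1=\alpha_1$ and $\arg\kappa_2=-\alpha_2$ with $\alpha_j\in(0,\pi)$. The argument of $t_1-\lambda_1\kappa_1$ lies in $(\alpha_1-\pi,0)$, so $2\alpha_1+\alpha_2<\pi$. In the same way $\alpha_1+2\alpha_2<\pi$.
\end{proof}

Let $A=\sqrt{\kappa_1-s^2}$ and $B=\sqrt{\kappa_2-s^2}$ be the roots with positive real part. Changing the sign of $u$ or of $\Phi_3$ in \eqref{data} only replaces $M$ by a congruent surface. So we may assume $y(u)=-isAB$. The function
$$G=\zeta(z-u)-\zeta(z)+\zeta(u)=\frac{y-isAB}{w+s^2}$$
has degree two, poles at the ends, and satisfies $G\circ\iota=G$. Put $F=G+is$. Then $dF=-2\Phi_1$, so $x_1=-\frac12\Re F$ up to a constant. Comparing divisors and residues, we may take
\begin{equation}\label{phi3}
\Phi_3=(isG-AB)\,dz=\frac{is\,dw}{2(w+s^2)}-\frac{AB\,w\,dw}{2y(w+s^2)} .
\end{equation}
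By the addition formula $G^2=\wp(z)+\wp(z-u)+\wp(u)$, the two coefficients in \eqref{data} have sum $G^2-A^2-B^2-s^2$. Their product is $(isG-AB)^2$ and their difference is $dF/dz$. Hence
\begin{equation}\label{quartic}
\Big(\frac{dF}{dz}\Big)^2=R(F)^2:=\big(F^2-(A+B)^2\big)\big((F-2is)^2-(A-B)^2\big).
\end{equation}
Among the four critical values of $F$, the value $A+B$ has strictly the largest real part, and $-(A+B)$ strictly the smallest. Define
$$L=\mathrm{p.v.}\!\int\frac{(isF+s^2-AB)\,dF}{R(F)},\qquad J=\int_0^\infty\frac{AB\sqrt w\,dw}{(w+s^2)\sqrt{w+\kappa_1}\sqrt{w+\kappa_2}} .$$
The first integral runs over the two rays $F=(A+B)t$, $|t|\ge1$, with $t$ increasing and $R(F)\sim F^2$ at infinity. The second uses principal square roots.

\begin{lemma}\label{lem:identity}
For all $s>0$ and all $A,B$ with positive real part, $2L=-J-\pi s$, where $\kappa_1=A^2+s^2$ and $\kappa_2=B^2+s^2$.
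\end{lemma}

\begin{proof}
Formulas \eqref{phi3} and \eqref{quartic} do not depend on the period conditions. Let $\gamma\subset T$ be the closure of the preimage under $F$ of the two rays. It is a closed curve passing smoothly through both poles of $\Phi_3$, and the principal value of $\int_\gamma\Phi_3$ is $\pm2L$.

Suppose that $0<\kappa_1<\kappa_2$ are real and fixed. The closed curve $\beta=\{0\le w\le\infty\}$ passes through one pole, and by \eqref{phi3} the principal value of $\int_\beta\Phi_3$ is $\pm J$. As $s\to0$, $F$ tends to $y/w$, whose square is $w+\kappa_1+\kappa_2+\kappa_1\kappa_2/w$. So $\gamma$ tends to $\beta$, and the two curves are homologous in $T$ for small $s$. Their principal values then differ by half residues, so $2L=\pm J+k\pi s$ for some integer $k$.

Both sides are holomorphic in $(A,B)$ and analytic in $s$. Therefore the relation holds for all parameters, with a fixed sign and a fixed $k$. If $A=B>0$ and $\kappa=A^2+s^2$, then
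$$L=-\kappa\int_{2A}^\infty\frac{2F\,dF}{(F^2+4s^2)\sqrt{F^2-4A^2}}=-\frac{\pi\sqrt\kappa}{2},\qquad J=\frac{\pi A^2}{\sqrt\kappa+s}=\pi(\sqrt\kappa-s).$$
This determines the sign and $k$.
\end{proof}

The next lemma is the main use of embeddedness.

\begin{lemma}\label{lem:embedded}
We have $h=2\pi s$ and $\Re J=\pi s$. Moreover,
\begin{equation}\label{apriori}
|\wp(u+\omega)-e|<9\max\{|\kappa_1|,|\kappa_2|\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_\pm$ be the point where $F=\pm(A+B)$. It is fixed by $\iota$. The set $\{\Re F\ge\Re(A+B)\}\subset M$ consists of two closed half-planes, one at each end, that meet only at $P_+$. It is simply connected, so we can lift it to $\r^3$ and put $P_+$ at the origin. Its boundary lifts to a set $C$ in the plane $\{x_1=0\}$, formed by two curves that meet at the origin and are exchanged by $(x_2,x_3)\mapsto(-x_2,-x_3)$.

On the half-plane at $E_2$, where $dF/dz\sim F^2$, there is a constant $d_+$ such that
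$$x_2=-\tfrac12\Im F+O(1),\qquad x_3=d_+-s\arg F+o(1)\qquad\text{as }F\to\infty .$$
Thus $C$ has two rays along which $x_2\to+\infty$, with limit heights $\pi s/2+d_+$ and $\pi s/2-d_+$. Along its other two rays $x_2\to-\infty$.

We claim that $2|d_+|<h$. The first two rays bound a region $\Omega$ of the plane, containing a half-strip between their limit heights, on which $x_2$ is bounded below. If $2|d_+|>h$, the upward translate of $C$ by $h$ has a ray ending in $\Omega$. This translate is connected, and it is disjoint from $C$ because $M$ is embedded. So it lies in $\Omega$. This is impossible, since $x_2$ is not bounded below on it. If $2|d_+|=h$, the two ends of $M$ are at distance zero, contrary to the maximum principle at infinity. The claim follows.

The same argument at $P_-$ gives $x_3-x_3(P_-)=d_--s\arg(-F)+o(1)$ at $E_2$, with $2|d_-|<h$. Since $\Re L=d_+-d_-$, we get $|\Re L|<h$. Indenting the curve $\gamma$ of Lemma \ref{lem:identity} at both poles changes its principal value by $0$ or $\pm2\pi s$. So $2\Re L\in h\z$, by \eqref{periods} and \eqref{s}. Therefore
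\begin{equation}\label{three}
\Re J+\pi s=-2\Re L\in\{-h,0,h\}.
\end{equation}

For $w>0$, let $\beta_j\in(0,\pi)$ be the angle that the real interval $[-w,s^2]$ subtends at $\kappa_j$. By Lemma \ref{lem:kappa}, the integrand of $J$ has argument $(\beta_1-\beta_2)/2$. Hence $\Re J>0$. Now \eqref{three} gives $\Re J+\pi s=2\pi s/N$, which forces $N=1$ and $\Re J=\pi s$.

Finally, let $r_0=\min|\kappa_j|$ and suppose that $s^2\le r_0/9$. Since $\Re\kappa_j>0$, we have $\beta_j\le\pi/2+\arcsin(1/9)$. So $\cos\frac12(\beta_1-\beta_2)\ge0.66$. Also $|\kappa_j-s^2|/|\kappa_j+w|\ge(r_0-s^2)/(r_0+w)$. Consequently
$$\Re J\ge0.66\int_0^\infty\frac{(r_0-s^2)\sqrt w\,dw}{(w+s^2)(w+r_0)}=0.66\,\pi(\sqrt{r_0}-s)\ge1.32\,\pi s,$$
a contradiction. Thus $s^2>r_0/9$. This proves \eqref{apriori}, because $(\wp(u)-e)(\wp(u+\omega)-e)=\kappa_1\kappa_2$.
\end{proof}

We now change the coordinate on $T$. Dividing $z$ by a shortest period, and replacing $M$ by a mirror image if necessary, we may assume that
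$$\Gamma=\z+\tau\z,\qquad|\tau|\ge1,\qquad0\le\Re\tau\le\tfrac12,\qquad b:=\Im\tau\ge\tfrac{\sqrt3}2 .$$
Replacing $u$ by $\pm u$ plus a period, we may also assume that $0\le\Im u\le b/2$. Equivalently, $|q|\le|\xi|\le1$.

Inequality \eqref{apriori} is unaffected by these changes. The periods of $(\wp-e)\,dz$ now lie on a real line through the origin. They are $-\Lambda$ and $2\pi i-\tau\Lambda$, where $\Lambda=e+\eta$. The triple $(\tau,\omega,u)$ determines the two forms in \eqref{data} up to a common real factor, so it determines $M$ up to a similarity. \emph{It remains to show that there is at most one such triple.}

\begin{lemma}\label{lem:torus}
We have $\omega=\omega_0$, $b>0.94$ and
\begin{equation}\label{curve}
\Re(1/q)=4\pi b-2-\Re f_1(q).
\end{equation}
\end{lemma}

\begin{proof}
Here $|q|<0.066$ and $\Re q\ge0$. For $\omega=1/2$, $\tau/2$ and $\omega_0$, the number $\Lambda/4\pi^2$ equals respectively
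$$\frac14+2\sum_{k\ge1}\frac{q^{2k}}{(1+q^{2k})^2},\qquad p_0(-q),\qquad p_0(q).$$
In each case $\Lambda\ne0$. So the periods are collinear exactly when $\Re(4\pi^2/\Lambda)=2\pi b$, and $2\pi b>5.4$. In the first case $|4\pi^2/\Lambda|<4.2$. In the second, Lemma \ref{lem:series} gives $\Re(4\pi^2/\Lambda)<1.1$. Hence $\omega=\omega_0$, and \eqref{curve} follows.

The left side of \eqref{curve} is at most $e^{\pi b}\cos(\pi\sqrt{1-b^2})$ when $b\le1$. This is less than $6.1$ for $b\le0.92$, and less than $9.2$ for $b\le0.94$. The right side exceeds $8.8$ in all cases, and exceeds $9.5$ for $b\ge0.92$. So $b>0.94$.
\end{proof}

From now on $b\ge0.94$, so that $|q|\le e^{-0.94\pi}<0.05218$. Write
$$q=e^{-\pi b+i\varphi},\qquad 1/q=X-iY .$$
By Lemma \ref{lem:series}, equation \eqref{curve} has exactly one solution $\varphi\in(0,\pi/2)$ for each $b\ge0.94$, and this solution depends smoothly on $b$. We can therefore define two real functions of $b$ by
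$$m=\frac{\Re D}{\Im D},\qquad n=\Re\Big[(1-im)\frac{2q}{1+q}\Big].$$

\begin{lemma}\label{lem:mn}
For $b\ge0.94$ we have $\Im D>0$, $0<m\le0.357$ and $0<n\le0.087$. For $0.94\le b\le1$,
$$0.97\le\varphi'\le1.14,\quad-2\le\frac{m'}m\le-1.38,\quad\frac{n'}n\le-4.3,\quad m\ge0.316,\quad n\ge0.0647 .$$
For $b\ge1$ we have $bm\le0.322$, $b^2n\le0.0654$ and $b\cot\varphi\le0.515$.
\end{lemma}

\begin{proof}
By \eqref{curve}, $|X-4\pi b+2|\le0.017$. Hence $\cos\varphi\le0.513$, $Y\ge16.44$, $X/Y\le0.6$ and $(X-4)/Y\le0.355$. Differentiating $X=e^{\pi b}\cos\varphi$ and $Y=e^{\pi b}\sin\varphi$ gives
$$\varphi'=\frac{\pi X-X'}{Y},\qquad\frac{Y'}{Y}=\pi+\varphi'\cot\varphi .$$
Also $|X'-4\pi|\le0.033(\pi+|\varphi'|)$. It follows that $0<\varphi'\le1.14$ and $|(\log q)'|\le3.35$.

Let $[c]$ stand for a function of $b$ that is bounded by $c$ and whose derivative is bounded by $7c$. By Lemma \ref{lem:series}, $f_1=[0.017]$ and $f_2=[0.03]$. Thus $1/D=X_2-iY_2$ and $m=X_2/Y_2$, where
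$$X=4\pi b-2+[0.017],\qquad X_2=4\pi b-6+[0.047],\qquad Y_2=Y+[0.03].$$
This gives $|Y_2'/Y_2-Y'/Y|\le0.02$ and $0<X_2'/X_2\le2.237$. For $b\ge1$ we have $X_2'/X_2\le1.98$, and for $b\le1$ we have $X_2'/X_2\ge1.85$. So $m$ is decreasing, and $m'/m<-1$ for $b\ge1$. Evaluating at the two endpoints,
$$m(0.94)\le0.357,\qquad0.316\le m(1)\le0.322,\qquad0.512\le\cot\varphi(1)\le0.515 .$$
The formula for $\varphi'$ gives $\varphi'\ge\pi m-0.016$. On $[0.94,1]$ we conclude that $\varphi'\ge0.97$ and $3.638\le Y'/Y\le3.826$. The bounds for $m'/m$ follow. For $b\ge1$ we have $(\log\cot\varphi)'=X'/X-Y'/Y<-1$. So $bm$ and $b\cot\varphi$ decrease there.

Finally,
$$n=\frac{2(X+1+mY)}{e^{2\pi b}+2X+1},\qquad X+1+mY=8\pi b-7+[0.09].$$
The logarithmic derivative of the numerator is at most $1.56$. That of the denominator is at least $2\pi-4\pi Xe^{-2\pi b}\ge5.94$. So $n'/n\le-4.3$ for all $b\ge0.94$. The remaining claims follow from $n(0.94)\le0.087$ and $0.0647\le n(1)\le0.0654$.
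\end{proof}

We next write the conditions on $u$. The residue condition \eqref{s} now reads
\begin{equation}\label{phase0}
(\wp(u)-e)/p_0^2<0 .
\end{equation}
By \eqref{classical}, $(\wp(u)-e)\cdot4\pi^2(p-p_0)=-\pi^4\theta_2^4\theta_4^4$. So \eqref{phase0} says that $(p-p_0)D>0$. Equivalently,
\begin{equation}\label{phase}
\Re(p-p_0)=-m\Im(p-p_0)>0 .
\end{equation}
Inequality \eqref{apriori} becomes
\begin{equation}\label{bound}
|p-p_0|<\tfrac94\max\{|\theta_2|^4,|\theta_4|^4\}<3.4 .
\end{equation}
Since $\Phi_3$ vanishes at $\omega_0$,
$$\frac{\Phi_3}{\operatorname{Res}_u\Phi_3}=\Big(\frac{\theta_1'}{\theta_1}(z-u)-\frac{\theta_1'}{\theta_1}(z)-2\pi iW\Big)dz .$$
Modulo $2\pi i\z$, the periods of this form are $-2\pi iW$ and $2\pi i(u-\tau W)$. As $h=2\pi s$, the vertical period condition is
\begin{equation}\label{vertical}
\Re W\in\z,\qquad\Re(u-\tau W)\in\z .
\end{equation}

To estimate the series in \eqref{Wp}, put $\nu=|\xi|+|\xi|^{-1}$ and use $|\xi|^k+|\xi|^{-k}\le\nu^k$. For $|q|\le|\xi|\le1$ this gives
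\begin{equation}\label{crude}
|W_1|\le1.07|q|,\qquad|\rho|+|p_0|\le0.24 .
\end{equation}
It is convenient to write
$$p-p_0=W(1-W)-\frac{2q}{1+q}+\sigma,\qquad\sigma=\rho+\frac{2q}{1+q}-p_0 .$$
The part of $\sigma$ that does not involve $\xi$ is $-6q^3-10q^5+\cdots$. The rest is majorized by $\sum 2k|q|^{2k}\nu/(1-|q|^{2k}\nu)$. On the region
$$\mathcal R=\{|q|\le e^{-0.94\pi},\ \nu\le2.8\},$$
which is convex in the coordinates $(\log q,\log\xi)$, we obtain
\begin{equation}\label{fine}
\begin{aligned}
|W_1|&\le0.0078,&\quad|q\partial_qW_1|&\le0.0156,&\quad|\xi\partial_\xi W_1|&\le0.0078,\\
|\sigma|&\le0.0164,&|q\partial_q\sigma|&\le0.034,&|\xi\partial_\xi\sigma|&\le0.0156 .
\end{aligned}
\end{equation}
If $b\ge1$ and $\nu\le2.8b$, the same majorant gives $|\sigma|\le0.0111/b^2$.

\begin{lemma}\label{lem:box}
We have $b<1$, $(q,\xi)\in\mathcal R$, and $W=-i\varepsilon$ with $0.477\le\varepsilon\le0.557$. Put
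$$\delta=\int_{-i\varepsilon}^{-i\varepsilon-W_1}\frac{da}{a(1-a)},\qquad r=\Re[(1-im)\sigma].$$
Then
\begin{gather}
\log\xi=\log\frac{-i\varepsilon}{1+i\varepsilon}+\delta,\label{e0}\\
2\pi b\varepsilon=\varphi+\frac\pi2+\arctan\varepsilon-\Im\delta,\label{e1}\\
\varepsilon^2=m\varepsilon+n-r.\label{e2}
\end{gather}
\end{lemma}

\begin{proof}
Since $\Re(\xi/(1+\xi))\le1/2$, \eqref{vertical} and \eqref{crude} give $W=-j-i\varepsilon$, with $j\ge0$ an integer and $\varepsilon\in\r$. Then
$$W(1-W)=\varepsilon^2-j(j+1)-i(2j+1)\varepsilon .$$
If $j\ge1$, \eqref{phase} and \eqref{crude} give $\varepsilon^2>1.76$. Hence $|p-p_0|>3\sqrt{1.76}-0.24>3.7$, contrary to \eqref{bound}. So $W=-i\varepsilon$. By \eqref{vertical}, we may add an integer to $u$ so that
$$x:=\Re u=b\varepsilon .$$

Now $\theta_3'(u)/\theta_3(u)$ is real. By \eqref{classical} and \eqref{phase0}, $\theta_2\theta_4\theta_3(u)/(p_0\theta_1(u))$ is imaginary. So their product is imaginary. Using $|2\cos2\pi u|\le|q|+|q|^{-1}$ in the theta series, we find
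$$\theta_3'(u)=-4\pi c_1q\sin2\pi u,\qquad\theta_1(u)=2c_2q^{1/4}\sin\pi u,\qquad\frac{\theta_2\theta_4}{p_0}=c_3q^{-3/4},$$
where $|c_1-1|\le0.006$, $|c_2-1|\le0.056$ and $|c_3-1|\le0.009$. The product is $-4\pi(c_1c_3/c_2)\cos\pi u$, and $|\arg(c_1c_3/c_2)|\le0.072$. It follows that $|\cos\pi x|\le\tan(0.072)\,|\sin\pi x|$. Therefore
\begin{equation}\label{half}
\operatorname{dist}(x,\tfrac12+\z)\le0.023,\qquad\text{and in particular }|\varepsilon|\ge0.477/b .
\end{equation}

We have $\xi/(1+\xi)=-i\varepsilon-W_1$, which is \eqref{e0}. By \eqref{crude} and \eqref{half}, this quotient has modulus at least $0.424/b$. So $|\xi|\ge0.29/b$ and $\nu\le3.45b+0.31$. This improves \eqref{crude} to $|W_1|\le1.02|q|^2\nu\le0.02|\varepsilon|$. Hence $|\delta|\le0.021$. Returning to \eqref{e0}, we get $\nu\le2.8\max\{1,b\}$, so the bounds for $\sigma$ apply.

Equation \eqref{e2} is the equality in \eqref{phase}. The inequality $\Im(p-p_0)<0$ gives $\varepsilon>-|2q/(1+q)|-|\sigma|>-0.13/b$. By \eqref{half}, $\varepsilon$ is positive. We have $|r|\le0.0175$ if $b\le1$, and $|r|\le0.0117/b^2$ if $b\ge1$. So \eqref{e2} and Lemma \ref{lem:mn} give $x\le b(m+\sqrt{n+|r|})<0.7$. Thus $0.477\le x\le0.523$. Since $2\pi x\equiv\varphi-\arg\xi$ modulo $2\pi$, \eqref{e0} now yields \eqref{e1}.

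Suppose that $b\ge1$. Then $\pi/2-\varphi\le\arctan(0.515/b)\le\arctan\varepsilon+0.038$. So \eqref{e1} gives $2\pi x\ge\pi-0.059$, and $x>0.49$. Hence $x(x-0.322)>0.082$. But multiplying \eqref{e2} by $b^2$ gives $x(x-0.322)\le0.0654+0.0117<0.078$. This contradiction shows that $b<1$. The bounds for $\varepsilon=x/b$ follow.
\end{proof}

\begin{lemma}\label{lem:unique}
At most one pair $(q,\xi)$ with $b\ge0.94$ satisfies \eqref{curve} and the conclusions of Lemma \ref{lem:box}.
\end{lemma}

\begin{proof}
Take two such pairs, and mark the quantities of the second with a tilde. Assume that $\Delta=\tilde b-b\ge0$, and put
$$l=|\log(\tilde\varepsilon/\varepsilon)|,\qquad k=|\log\tilde\xi-\log\xi| .$$
By Lemma \ref{lem:mn}, $|\log\tilde q-\log q|\le3.35\Delta$. Since $\mathcal R$ is convex, \eqref{fine} gives
\begin{equation}\label{lip}
|\tilde W_1-W_1|\le0.0523\Delta+0.0078k,\qquad|\tilde\sigma-\sigma|\le0.114\Delta+0.0156k .
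\end{equation}

Regard $\delta$ as a function of $\varepsilon\in[0.477,0.557]$ and of $W_1$, with $|W_1|\le0.0078$. On the path of integration, $|a(1-a)|\ge0.516$ and $|1-2a|\le1.513$. So $|\partial\delta/\partial W_1|\le1.94$ and $|\partial\delta/\partial\varepsilon|\le0.045$. By \eqref{e0}, $k\le0.903\,l+|\tilde\delta-\delta|$. Combining these with \eqref{lip},
\begin{equation}\label{dd}
|\tilde\delta-\delta|\le0.104\Delta+0.04\,l .
\end{equation}

Subtract the two equations \eqref{e1}. By the mean value theorem, there is $c\in(0,0.815)$ with
\begin{equation}\label{diff}
(2\pi b-c)(\varepsilon-\tilde\varepsilon)=2\pi\tilde\varepsilon\Delta-(\tilde\varphi-\varphi)+\Im(\tilde\delta-\delta).
\end{equation}
Note that $2\pi b-c\ge5.09$ and $|\varepsilon-\tilde\varepsilon|\ge0.477\,l$. If $\Delta=0$, then $\tilde q=q$, and \eqref{dd} and \eqref{diff} give $l=0$. Then $k=0$ too, and the pairs coincide.

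Suppose that $\Delta>0$. The right side of \eqref{diff} is at least $1.7\Delta-0.04\,l$, so $\tilde\varepsilon<\varepsilon$. Then $\varepsilon-\tilde\varepsilon\ge\tilde\varepsilon l$. Using $\varphi'\ge0.97$, we get
$$5.09\,\tilde\varepsilon\,l\le(2\pi\tilde\varepsilon-0.866)\Delta+0.04\,l .$$
Since $0.477\le\tilde\varepsilon\le0.557$, this gives $l\le0.95\Delta$, and hence $k\le\Delta$. Now $|1-im|\le1.062$ and $|m'|\le0.72$. So \eqref{fine} and \eqref{lip} give
$$|\tilde r-r|\le1.062\cdot0.13\,\Delta+0.72\cdot0.0164\,\Delta\le0.15\Delta .$$

Put $\mu=\tilde\varepsilon/\varepsilon$, so that $e^{-0.95\Delta}\le\mu<1$. Multiply the first equation \eqref{e2} by $\mu^2$ and subtract the second. The result is
$$(\mu m-\tilde m)\tilde\varepsilon+(\mu^2n-\tilde n)=(r-\tilde r)-(1-\mu^2)r .$$
By Lemma \ref{lem:mn}, $m\ge\tilde me^{1.38\Delta}$ and $n\ge\tilde ne^{4.3\Delta}$. So the left side is at least
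$$0.316\cdot0.477\,(1.38-0.95)\Delta+0.0647\,(4.3-1.9)\Delta>0.22\Delta .$$
The right side is at most $0.15\Delta+1.9\cdot0.0175\,\Delta<0.19\Delta$. This is a contradiction.
\end{proof}

The pair $(q,\xi)$ determines $\tau$ and the point $u\in T$, and $\omega=\omega_0$. So, up to a similarity, at most one surface satisfies the hypotheses of Theorem \ref{th:main}. By \cite{hkw}, the quotient of $\mathcal H_1$ by its period satisfies them. This completes the proof. \qed

\begin{remark}
The numerical solution of \eqref{curve}, \eqref{e1} and \eqref{e2} is $b\approx0.944$, $\Re\tau\approx0.330$ and $\varepsilon\approx0.523$. Thus $|\tau|\approx1$, in agreement with the fact that the torus of $\mathcal H_1$ is rhombic. These values are not used in the proof.
\end{remark}

\section{Proof of Theorem \ref{th:class}}

Let $\ell$ be the number of ends of $M$. The total curvature formula of Section 2 gives $\ell+\mathcal W=4$. We consider the three types of ends in turn.

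If the ends are planar, then $\mathcal W=\ell=2$. A properly embedded minimal torus with two planar ends in $\r^3/\langle\t\rangle$ is a quotient of a Riemann example \cite{lrw} (see also \cite{mpr}).

If the ends are of Scherk type, then $\mathcal W=0$ and $\ell=4$. The lift of $M$ is connected and asymptotic to four half-planes. Its area in a ball of radius $R$ is therefore asymptotic to $2\pi R^2$. By \cite{mw}, a connected properly immersed minimal surface with infinite symmetry group and area growth constant less than $3\pi$ is a plane, a catenoid or a singly periodic Scherk surface. Only the last can occur here.

If the ends are helicoidal, then $\mathcal W\ge\ell$, so $\ell\le2$. The residue theorem for $\Phi_3$ excludes $\ell=1$. Hence $\ell=2$, and the lift of $M$ is $\mathcal H_1$ by Theorem \ref{th:main}. \qed

\end{document}
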